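\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[title]{appendix}
\usepackage{hyperref}

\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\np}{\nabla^\perp}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
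\allowdisplaybreaks

\begin{document}
\title{Locally dissipative solutions for the strong Onsager conjecture in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Giri and Radu constructed nonconservative weak solutions of the two-dimensional Euler equations in $C^\gamma$ for each $\gamma<\frac13$, and Du, Li and Ye showed that their total energy can be any smooth positive function. The strong Onsager conjecture asks for such solutions that also satisfy the local energy inequality. In H\"older spaces this was known in three dimensions for $\gamma<\frac17$, by work of De Lellis and Kwon.

We prove the strong conjecture for all $\gamma<\frac13$ in two dimensions, and hence in every dimension $d\ge2$. We prescribe both the total energy and the local energy balance. The energy may be any positive function of class $C^{0,\sigma}$, and the solution then lies in $C^\gamma$ for all $\gamma<\frac{\sigma}{2+\sigma}$, which is sharp up to the endpoint. We also show that wild initial data remain dense when the local energy inequality is imposed. The main new step converts an error in the energy current into a Reynolds stress of admissible size. It uses steady two-dimensional flows whose speed varies along every streamline.
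\end{abstract}
\noindent\textit{Keywords}: Onsager's conjecture; local energy inequality; Euler equations; convex integration.

\tableofcontents

\section{Introduction and main results}

We consider the incompressible Euler equations
\begin{equation}\label{e:E}
\partial_tv+\div(v\otimes v)+\nabla p=0,\qquad \div v=0
\end{equation}
on $\T^2\times[0,T]$, where $\T^2=\R^2/\Z^2$. The local energy balance of a continuous weak solution is the distribution
\[
\mathcal D[v]:=\partial_t\frac{|v|^2}2+\div\Big(\Big(\frac{|v|^2}2+p\Big)v\Big).
\]
It vanishes for smooth solutions. Strong $L^3$ limits of suitable Navier--Stokes solutions satisfy the \emph{local energy inequality} $\mathcal D[v]\le0$; see Duchon and Robert \cite{DR}.

Onsager \cite{Ons} predicted that the H\"older exponent $\frac13$ separates two regimes:
\begin{enumerate}
\item[(a)] weak solutions in $C^\gamma$ with $\gamma>\frac13$ conserve energy;
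\item[(b)] for $\gamma<\frac13$ some weak solutions in $C^\gamma$ dissipate energy.
\end{enumerate}
Part (a) is due to Eyink \cite{Ey} and Constantin, E and Titi \cite{CET}, and its local form is in \cite{DR}. The approach to (b) by convex integration was initiated by De Lellis and Sz\'ekelyhidi \cite{DS09,DS13}. In three dimensions Isett \cite{Is18} reached every $\gamma<\frac13$, and later all these exponents with a single solution \cite{Is24}. Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV} prescribed a smooth energy profile. Rough profiles were treated by Isett and Oh \cite{IO} for $\gamma<\frac15$ and by De Rosa and Tione \cite{DT} for $\gamma<\frac13$. In two dimensions, Giri and Radu \cite{GR} constructed nonconservative solutions for each $\gamma<\frac13$. Du, Li and Ye \cite{DLY} then proved that, for each such $\gamma$, every smooth positive function is the energy of a solution in $C^\gamma(\T^2\times[0,T])$.

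These H\"older constructions do not control the sign of $\mathcal D[v]$. Bounded solutions with the local energy inequality were found by De Lellis and Sz\'ekelyhidi \cite{DS10}; see also Gebhard and Kolumb\'an \cite{GK} for the two-dimensional case. In three dimensions, Isett \cite{Is22} obtained such solutions in $C^\gamma$ for $\gamma<\frac1{15}$, and De Lellis and Kwon \cite{DK} for $\gamma<\frac17$. Giri, Kwon and Novack \cite{GKN} reached the exponent $\frac13$ in the scale $B^\gamma_{3,\infty}$, using intermittent flows. They also gave a heuristic argument that Nash iterations in H\"older spaces cannot pass $\frac14$. To our knowledge $\frac17$ has remained the best H\"older exponent. The following question, known as the strong Onsager conjecture (\cite{Is22} and \cite[Problem~3]{BV}), was therefore open in every dimension.
\begin{center}
{\bf For every $\gamma<\frac13$, are there weak solutions in $C^\gamma$ that dissipate energy and satisfy the local energy inequality?}
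\end{center}

We answer it by extending the main theorem of \cite{DLY} from the total energy to the local energy balance.

\begin{thm}\label{main0}
Let $T>0$ and $0<\sigma\le1$. Let $e\in C^{0,\sigma}([0,T])$ be positive, and let $\mu\in C^\infty(\T^2\times[0,T])$ have zero spatial mean at each time. Then \eqref{e:E} has a weak solution $(v,p)$, with $p$ continuous, such that
\[
v\in C^\gamma(\T^2\times[0,T])\qquad\text{for every }0<\gamma<\frac{\sigma}{2+\sigma},
\]
and
\[
\int_{\T^2}|v(x,t)|^2\dd x=e(t)\quad\text{for all }t\in[0,T],\qquad \mathcal D[v]=\tfrac12e'+\mu .
\]
\end{thm}

In particular, every smooth function equals $\mathcal D[v]$ for a solution that lies in $C^\gamma$ for all $\gamma<\frac13$. A flow on $\T^2$ is also a flow on $\T^d$, so the case $\sigma=1$, $\mu=0$ gives the following.

\begin{cor}\label{cor}
Let $d\ge2$, and let $e:[0,T]\to(0,\infty)$ be Lipschitz and nonincreasing. There is a weak solution of the Euler equations on $\T^d\times[0,T]$ that has energy $e$, satisfies the local energy inequality, and lies in $C^\gamma$ for every $\gamma<\frac13$.
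\end{cor}

\begin{rem}
The threshold $\frac{\sigma}{2+\sigma}$ cannot be raised. Indeed, the energy of a $C^\gamma$ solution with $\gamma<\frac13$ is H\"older continuous with exponent $\frac{2\gamma}{1-\gamma}$ \cite{Is13}, and it is constant if $\gamma>\frac13$. We do not reach the threshold itself. In particular, we do not decide whether a solution in $C^{1/3}$ can dissipate energy.
\end{rem}

Our second result concerns the Cauchy problem. We strengthen the notion of wild datum used by Daneri, Runa and Sz\'ekelyhidi \cite{DRS} and in \cite{DLY}.

\begin{defn}
A divergence-free field is \emph{strongly wild} if it is the initial value of infinitely many weak solutions on $\T^2\times[0,T]$ that lie in $C^\gamma$ for every $\gamma<\frac13$, have strictly decreasing energy, and satisfy the local energy inequality.
\end{defn}

\begin{thm}\label{main1}
Let $0<\gamma<\frac13$. Every smooth divergence-free field on $\T^2$ is a limit in $C^\gamma(\T^2)$ of strongly wild data. Consequently, for $\gamma'<\gamma$, these data are $C^{\gamma'}$-dense among the divergence-free fields in $C^\gamma(\T^2)$.
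\end{thm}

For solutions with decreasing total energy only, the last assertion is the second theorem of \cite{DLY}.

\section{Overview of the approach}

As in \cite{Is22,DK}, an approximate solution has three errors: a stress $R$, an unresolved energy $\kappa$ and an energy current $\varphi$. Suppose that we add waves of amplitude $U$ and frequency $\lambda$, modulated on a time scale $\tau$, and put $\varepsilon=(\tau\lambda U)^{-1}\ll1$. The new stress is then at best of size $\varepsilon U^2$, and the new current is of size $\varepsilon U^3$. The next waves have amplitude about $\varepsilon^{1/2}U$, so their cubic flux can carry only a current of size $\varepsilon^{3/2}U^3$. This mismatch is the barrier at $\frac14$ described in \cite{GKN}.

We do not pass the current to the next stage. We remove it by means of the waves that created it. A divergence-free stress $\Sigma$ does not affect the momentum equation, but in a flow $W$ it produces the current $\Sigma W$. A small change of the velocity, or of $\kappa$, also produces a current that is linear in the change. Proposition~\ref{p:current} shows that these three effects together produce \emph{any} current, provided that $W$ is nondegenerate. In particular, the speed of $W$ must vary along its streamlines. A current of size $\varepsilon U^3$ is thus exchanged for a stress of size $\varepsilon U^2$, which is affordable.

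Shear flows are degenerate in this sense, so we do not separate the directions as in \cite{GR,DLY}. We return to superpositions of plane waves of equal wavelength, as in \cite{CDS}, with phases transported by the coarse flow, as in \cite{BDIS}. Three difficulties arise.

First, transport changes the wavelengths, and the superposition is then no longer steady. We restore steadiness to high order by solving $\Delta\Psi=F(\Psi)$ with an adjustable polynomial $F$. The wavelengths can be corrected independently as long as the amplitudes are distinct.

Second, old waves must be replaced by new ones before their phases are too distorted, and the energy of the waves must not drop meanwhile. Some amplitudes must therefore cross. We build a resonance $2\xi_1+2\xi_2=3\xi_3$ into every other generation of waves, and this removes the degeneracy at the crossings.

Third, nondegeneracy is ensured by letting at most two waves dominate at any time, so that their stress is far from isotropic. The anisotropic part is constant in space and therefore exerts no force. It oscillates in time with mean zero, so the work it does can be stored in $\kappa$.

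Several other ideas are borrowed. Averaging over fast oscillations in time is used in \cite{CL,GR}, and the repeated absorption of errors within one stage goes back to K\"all\'en \cite{Ka}. The use of brackets to invert an underdetermined operator follows Gromov \cite[\S2.3.8]{Gr}. Isett \cite{Is24} varied the parameters along the iteration in order to reach all exponents at once. All our formulas in one stage are local, and we estimate them in a Gevrey class, so the approximate solutions are never mollified.

\medskip
\noindent{\bf Organization of this paper.}
Section~\ref{s:iter} states the iteration propositions and deduces Theorem~\ref{main0}. Sections~\ref{s:waves}--\ref{s:current} construct the waves and solve the equation for the current. Sections~\ref{s:identity} and~\ref{s:proof} carry out one stage. Theorem~\ref{main1} is proved in Section~\ref{s:wild}. The appendices contain a lemma on streamlines and the Gevrey estimates.

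\medskip
\noindent{\bf Notation.}
We write $a^\perp=(-a_2,a_1)$, $\np=(-\partial_2,\partial_1)$ and $\{u,u'\}=\np u\cdot\nabla u'$. The matrix $\np\np\chi=\Delta\chi\,\Id-\nabla^2\chi$ is symmetric and divergence free. For a velocity $v$ we put $D_t=\partial_t+v\cdot\nabla$ and $\omega=\curl v$. For a vector field $J$ we put $\cL J=D_tJ-J\cdot\nabla v$, so that
\begin{equation}\label{e:Lie}
\div\cL J=D_t\div J\qquad\text{when }\div v=0 .
\end{equation}
For a finite family $Z=(Z_i)$ of vector fields, let
\[
|u|_{Z,n}=\max_{i_1,\dots,i_n}\|Z_{i_1}\cdots Z_{i_n}u\|_\infty,\qquad
\|u\|_Z=\sum_{n\ge0}\frac{|u|_{Z,n}}{(n!)^2}.
\]
A function is \emph{Gevrey} if $\|u\|_{\rho\partial}<\infty$ for some $\rho>0$, where $\partial$ is the family of coordinate derivatives. This class contains the analytic functions on compact sets, admits partitions of unity, and is closed under products, composition and integration. We write $\|\cdot\|_{v,\tau,U}$ for the norm given by $Z=\tau(D_t,U\partial_1,U\partial_2)$. It is nondecreasing in $\tau$ and $U$.

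\section{The construction of locally dissipative weak solutions}

\subsection{Iteration propositions}\label{s:iter}

We work with smooth solutions $(v,p,R,\kappa,\varphi)$ on $\T^2\times[0,T]$ of
\begin{equation}\label{e:sub}
\left\{
\begin{aligned}
&D_tv+\nabla p+\div R=0,\qquad \div v=0,\\
&D_t\kappa+R:\nabla v+\div\varphi=f .
\end{aligned}\right.
\end{equation}
Here $R$ is symmetric and $f$ is a given source. The trace of $R$ can be moved into $p$ without affecting the second line. Given the first line, the second is equivalent to
\begin{equation}\label{e:total}
\partial_t\Big(\frac{|v|^2}2+\kappa\Big)+\div\Big(\Big(\frac{|v|^2}2+\kappa+p\Big)v+Rv+\varphi\Big)=f .
\end{equation}

\begin{prop}[One stage]\label{p:step}
For each integer $L\ge1$ there is $\bar\epsilon(L)\in(0,\frac12]$ with the following property. Let $0<\epsilon\le\bar\epsilon(L)$, $k\in\{1,\dots,L\}$, $0<\tau\le1$ and $\epsilon^L\le U\le1$. Let $(v,p,R,\kappa,\varphi)$ solve \eqref{e:sub} with $\tr R=0$. Suppose that, in the norm $\|\cdot\|=\|\cdot\|_{v,\tau,U}$,
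\begin{equation}\label{e:in}
\|v\|\le\epsilon^{-L},\quad \|\nabla v\|\le\tau^{-1},\quad \|R\|+\|\kappa\|\le\epsilon U^2,\quad \|\varphi\|\le\epsilon^kU^3 .
\end{equation}
Then there is a solution $(v',p',R',\kappa',\varphi')$ with the same source and with $\tr R'=0$ such that, for $\tau'=\epsilon^{k+2}\tau$ and $\|\cdot\|'=\|\cdot\|_{v',\tau',U}$,
\begin{equation}\label{e:out}
\begin{gathered}
\|v'\|'\le\epsilon^{-1}(1+\|v\|),\qquad \|\nabla v'\|'\le1/\tau',\qquad \|v'-v\|'\le\epsilon^{-1}U,\\
\|R'\|'+\|\kappa'\|'\le\epsilon^{k-1}U^2,\qquad \|\varphi'\|'\le\epsilon^L,
\end{gathered}
\end{equation}
and
\begin{equation}\label{e:gain}
\int_{\T^2}\Big(\frac{|v'|^2}2+\kappa'\Big)\dd x=\int_{\T^2}\Big(\frac{|v|^2}2+\kappa\Big)\dd x+U^2 .
\end{equation}
For fixed $L,\epsilon,k,\tau,U$, the new solution at a point is determined by the derivatives of the old one at that point.
\end{prop}

We now choose the parameters. Fix $\sigma\in(0,1]$, an integer $m_0\ge10$ and a number $C_0>(1+6/m_0)/\sigma$. For small $\delta_0>0$, put $\tau_0=\delta_0^{C_0}$ and $r_0=\delta_0^{(1+6/m_0)/\sigma}$, and define
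\[
\epsilon_q=\delta_q^{1/m_q^3},\qquad U_q^2=\frac{\delta_q}{\epsilon_q},\qquad \delta_{q+1}=\epsilon_q^{m_q}\delta_q,\qquad
\frac{\tau_{q+1}}{\tau_q}=\frac{r_{q+1}}{r_q}=\epsilon_q^{(m_q+6)/\sigma}.
\]
We take $\delta_0$ so small that $\epsilon_0\le\bar\epsilon(5m_0^3)$. We set $m_{q+1}=m_q+1$ if this choice gives $\epsilon_{q+1}\le\min\{\epsilon_0,\bar\epsilon(5m_{q+1}^3)\}$, and $m_{q+1}=m_q$ otherwise. Then $\epsilon_q\le\min\{\epsilon_0,\bar\epsilon(5m_q^3)\}$ for all $q$. Moreover $\delta_{q+1}\le\delta_q/2$, the sequence $U_q$ decreases, and $m_q\to\infty$. Since $\tau_{q+1}/\tau_q=(\delta_{q+1}/\delta_q)^{(1+6/m_q)/\sigma}$, induction and the Stolz--Ces\`aro theorem give
\begin{equation}\label{e:par}
\delta_q^{C_0}\le\tau_q\le r_q\le\delta_q^{(1+6/m_q)/\sigma},\qquad \lim_{q\to\infty}\frac{\log\tau_{q+1}}{\log\delta_q}=\frac1\sigma .
\end{equation}
Let $E_q=\sum_{j\ge q}U_j^2$, so that $E_q\le C\delta_q^{1/2}$.

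The data are a function $e\in C^{0,\sigma}([0,T])$ and a smooth vector field $Q(x,t)$. Extend $e$ to $\R$ by constants. Let $e_q$ be its mollification at scale $r_q$ by a fixed nonnegative Gevrey kernel supported in $[-1,1]$. Extend $Q$ smoothly with compact support in time, and let $Q_q$ be its smooth Fourier cutoff to space-time frequencies at most $\delta_q^{-1/2}$.

A \emph{state of level $q$} is a solution $(v_q,p_q,R_q,\kappa_q,\varphi_q)$ of \eqref{e:sub} with source $f_q=\frac12e_q'+\div Q_q$ and $\tr R_q=0$ such that, in the norm $\|\cdot\|_{(q)}=\|\cdot\|_{v_q,\tau_q,U_q}$,
\begin{equation}\label{e:level}
\begin{gathered}
\|v_q\|_{(q)}\le\delta_q^{-1/4},\qquad \|\nabla v_q\|_{(q)}\le\tau_q^{-1},\qquad \|R_q\|_{(q)}+\|\kappa_q\|_{(q)}\le\delta_q,\\
\|\varphi_q\|_{(q)}\le\delta_q^2,\qquad \int_{\T^2}\Big(\frac{|v_q|^2}2+\kappa_q\Big)\dd x=\frac{e_q}2-E_q .
\end{gathered}
\end{equation}

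\begin{prop}[Iteration]\label{p:iter}
Let $\delta_0$ be small in terms of $\sigma,m_0,C_0,Q$ and an upper bound for the H\"older seminorm of $e$. Then every state of level $0$ generates states of all levels, with
\begin{equation}\label{e:incr}
\|v_{q+1}-v_q\|_{C^\gamma(\T^2\times[0,T])}\le C(1+\|v_0\|_\infty)\,\delta_q^{\frac{1-\gamma}2-\frac2{m_q^3}}\,\tau_{q+1}^{-\gamma}\qquad(0<\gamma<1).
\end{equation}
For every $\gamma<\frac\sigma{2+\sigma}$ the fields $v_q$ converge in $C^\gamma$ to a weak solution $v$ with continuous pressure, energy $e$, and $\mathcal D[v]=\frac12e'+\div Q$.

Suppose that two such constructions have the same parameters and the same $Q$, that their energy profiles agree on $[0,t_0+r_0]$, and that their states of level $0$ agree on $[0,t_0]$. Then the two solutions agree on $[0,t_0]$.
\end{prop}

\begin{proof}
Given a state of level $q$, apply Proposition~\ref{p:step} with $L=5m_q^3$, $k=m_q+3$ and $(\epsilon,\tau,U)=(\epsilon_q,\tau_q,U_q)$. Its hypotheses hold because $\epsilon^L=\delta_q^5$, $\epsilon U^2=\delta_q$ and $\epsilon^kU^3\ge\delta_q^2$. Put $(v_{q+1},p_{q+1},R_{q+1})=(v',p',R')$ and
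\[
\kappa_{q+1}=\kappa'+\tfrac12(e_{q+1}-e_q),\qquad \varphi_{q+1}=\varphi'+Q_{q+1}-Q_q .
\]
This solves \eqref{e:sub} with source $f_{q+1}$, and \eqref{e:gain} gives the identity in \eqref{e:level}. We have $\tau_{q+1}\le\epsilon_0\tau'$ and $U_{q+1}\le U_q$, so $\|\cdot\|_{(q+1)}\le\|\cdot\|'$. By \eqref{e:out},
\[
\|v'\|'\le\epsilon_q^{-2}\delta_q^{-1/4}\le\delta_{q+1}^{-1/4},\qquad \|R'\|'+\|\kappa'\|'\le\epsilon_q\delta_{q+1},\qquad \|\varphi'\|'\le\delta_q^5 .
\]
It remains to bound the increments of the data. We have $\|e_q-e\|_\infty\le Cr_q^\sigma$ and $\|\partial_t^ne_q\|_\infty\le Cr_q^\sigma(C/r_q)^n(n!)^2$ for $n\ge1$. The ratio $\tau_q/r_q=\tau_0/r_0$ is small, so \eqref{e:par} gives
\[
\|e_{q+1}-e_q\|_{(q+1)}\le Cr_q^\sigma\le C\epsilon_q\delta_{q+1}.
\]
Since $Q$ is smooth, $\|Q_{q+1}-Q_q\|_\infty\le C\delta_q^5$. We use Bernstein's inequality and Lemma~\ref{l:gevrey}(c) with $\Phi=\delta_{q+1}^{-1/2}(x,t)$ and the family defining $\|\cdot\|'$. This is allowed because $\tau'\le\delta_{q+1}$ and $\|v'\|'\le\delta_{q+1}^{-1/4}$. As $\tau_{q+1}\le\epsilon_0\tau'$, we obtain $\|Q_{q+1}-Q_q\|_{(q+1)}\le C\delta_q^5$. For small $\delta_0$ these bounds prove \eqref{e:level} at level $q+1$.

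By \eqref{e:out}, the increment $w=v_{q+1}-v_q$ satisfies
\[
\|w\|_\infty\le\epsilon_q^{-1}U_q,\qquad \|\nabla w\|_\infty+\|(\partial_t+v_{q+1}\cdot\nabla)w\|_\infty\le C\epsilon_q^{-1}\tau_{q+1}^{-1}.
\]
Hence $\|v_q\|_\infty\le\|v_0\|_\infty+1$ for all $q$, and interpolation gives \eqref{e:incr}. By \eqref{e:par}, the right side of \eqref{e:incr} is $\delta_q^{(1-\gamma)/2-\gamma/\sigma+o(1)}$. This is summable if $\gamma<\frac\sigma{2+\sigma}$.

Normalize the pressures to have mean zero. Then $p_q=(-\Delta)^{-1}\div\div(v_q\otimes v_q+R_q)$ converges in $C_tL^2_x$, and the limit is continuous by the Schauder estimates. Since $R_q,\kappa_q,\varphi_q\to0$ uniformly, we can pass to the limit in the momentum equation, in \eqref{e:total} and in the identity of \eqref{e:level}. The last assertion follows from the locality in Proposition~\ref{p:step}.
\end{proof}

\noindent\textbf{Proposition~\ref{p:iter} implies Theorem~\ref{main0}.}
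Let $\mathbf n=(1,\sqrt2)/\sqrt3$. This direction is Diophantine, so $\mathbf n\cdot\nabla\mathsf q=\mu$ has a smooth solution $\mathsf q$. Take $Q=\mathsf q\,\mathbf n$ and $m_0=10$, and write $Q_0=\mathsf q_0\mathbf n$. It suffices to find $C_0$ such that a state of level $0$ exists for all small $\delta_0$.

Let $c=\|\mathsf q\|_\infty+2$, and let $\av\cdot$ denote the mean over a period. Choose $2\pi$-periodic Gevrey functions $V_1,V_2,V_3$ with mean zero and disjoint supports such that
\[
\av{V_1^3}=-\av{V_2^3}=2,\qquad \av{V_3^3}=0,\qquad \av{V_3^2}=1,\qquad (2c)^{2/3}\av{V_1^2+V_2^2}\le\tfrac14\min e .
\]
The last condition is achieved by concentrating $V_1$ and $V_2$. With $\bar e=e_0-2E_0$, put
\[
b_1=(c+\mathsf q_0)^{1/3},\qquad b_2=c^{1/3},\qquad b_3=\big(\bar e-b_1^2\av{V_1^2}-b_2^2\av{V_2^2}\big)^{1/2}.
\]
For small $\delta_0$ these functions are bounded above and below, and $\|\nabla_{x,t}^nb_j\|_\infty\le C(C/r_0)^n(n!)^2$. The function $a(x,t,z)=\sum_jb_jV_j(z)$ satisfies
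\[
\av a=0,\qquad \av{a^2}=\bar e,\qquad \tfrac12\av{a^3}=\mathsf q_0 .
\]
Let $K=r_0^{-40}$. Choose $\eta\in2\pi\Z^2$ such that $\mathbf n_K=\eta^\perp/K$ is within $C/K$ of $\mathbf n$. Let $\tilde V_j$ be a primitive of $V_j$, and define $p_0=0$ and
\begin{gather*}
v_0=K^{-1}\np\sum_jb_j\tilde V_j(\eta\cdot x),\qquad R_0=-\mathcal R\big(\partial_tv_0+\div(v_0\otimes v_0)\big),\\
\kappa_0=\tfrac12\big(\bar e-\|v_0\|_{L^2}^2\big),\qquad \varphi_0=\nabla\Delta^{-1}G-\kappa_0v_0-R_0v_0,\\
G=f_0-\partial_t\big(\tfrac12|v_0|^2+\kappa_0\big)-\div\big(\tfrac12|v_0|^2v_0\big).
\end{gather*}
Here $(\mathcal Ru)_{ij}=\Delta^{-1}(\partial_iu_j+\partial_ju_i-\delta_{ij}\div u)$ is the usual symmetric trace-free inverse of the divergence. The function $G$ has mean zero. So the momentum equation, \eqref{e:total} and the identity in \eqref{e:level} hold.

Call a function \emph{small} if it is $O(K^{-1/2})$ in $C^{1/4}_x$, uniformly in time. Then $v_0-a\,\mathbf n_K$ and its time derivative are small, where $a$ is evaluated at $z=\eta\cdot x$. Let $b$ be a polynomial in the $b_j$ and their first derivatives, and let $V$ be a fixed periodic function with mean zero. Writing $V(\eta\cdot x)$ as a divergence shows that
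\begin{equation}\label{e:small}
b\,V(\eta\cdot x)=\div(\text{small})+\text{small}.
\end{equation}
In particular $\kappa_0$ and $\partial_t\kappa_0$ are small. Since $\mathbf n_K\cdot\eta=0$, we have, up to terms as on the right of \eqref{e:small},
\begin{align*}
\partial_tv_0+\div(v_0\otimes v_0)&=\big(\partial_ta+\mathbf n_K\cdot\nabla_x(a^2-\bar e)\big)\mathbf n_K,\\
G&=\tfrac12\partial_t(\bar e-a^2)+\mathbf n_K\cdot\nabla_x\big(\mathsf q_0-\tfrac12a^3\big),
\end{align*}
where $\nabla_x$ is taken at fixed $z$. Both right sides have mean zero in $z$. By \eqref{e:small} and the Schauder estimates, $R_0$ and $\varphi_0$ are $O(K^{-1/2})$ in the supremum norm. Also $\|v_0\|_\infty\le C$ and $\|\nabla v_0\|_\infty\le CK$.

Finally, each field $u\in\{v_0,\nabla v_0,R_0,\kappa_0,\varphi_0\}$ satisfies $\|\nabla_{x,t}^nu\|_\infty\le K^{C_1(n+1)}(n!)^2$ with an absolute constant $C_1$. Lemma~\ref{l:gevrey}(b) then gives $\|u\|_{(0)}\le\|u\|_\infty+\delta_0^3$, provided that $C_0$ is large in terms of $\sigma$. This proves \eqref{e:level} at level $0$, and hence Theorem~\ref{main0}. \qed

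\medskip
The rest of this section proves Proposition~\ref{p:step}. The objects in Sections~\ref{s:waves}--\ref{s:current} do not depend on the solution being perturbed.

\subsection{Wave packets}\label{s:waves}

We use four packets, indexed by $\nu\in\Z/4\Z$, each consisting of three unit vectors $\xi_j$. Packet $0$ is
\[
\xi_1=\tfrac14(3,\sqrt7),\qquad \xi_2=\tfrac14(3,-\sqrt7),\qquad \xi_3=(1,0).
\]
Packet $1$ is chosen below. Packets $2$ and $3$ are obtained by rotating packets $0$ and $1$ through $\pi/2$.

To packet $0$ we attach two angles $\vartheta,\vartheta'\in\R/2\pi\Z$, with frequency vectors $\xi_1$ and $\xi_3/2$. The phases of its three waves are
\[
\theta_1=\vartheta,\qquad \theta_2=3\vartheta'-\vartheta,\qquad \theta_3=2\vartheta' .
\]
The integer relations between them are the multiples of
\begin{equation}\label{e:res}
2\theta_1+2\theta_2-3\theta_3=0 .
\end{equation}
Packet $2$ is treated in the same way. To an odd packet we attach three independent angles, which are the phases of its waves and have its vectors as frequencies. This gives ten angles $\vartheta_n$ with frequency vectors $g_n\in\R^2$. Put
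\[
\nabla_y=\sum_ng_n\partial_{\vartheta_n},\qquad\text{so that}\qquad \nabla_y\theta_j=\xi_j .
\]
The planes $y\mapsto(\vartheta_n+g_n\cdot y)_n$ are called \emph{leaves}. From now on $\av\cdot$ is the mean over all angles.

We choose packet $1$ so that every pair of adjacent packets, with its six waves and five angles, has the following properties.
\begin{enumerate}
\item[(F1)] No two of the six vectors are parallel or orthogonal.
\item[(F2)] $|\sum l_ng_n|\ge c|l|^{-6}$ for all $l\in\Z^5\setminus\{0\}$, with some $c>0$.
\item[(F3)] $|\sum l_ng_n|=1$ only if $\sum l_n\vartheta_n=\pm\theta_j$ for one of the six waves.
\end{enumerate}
Almost every choice works. This is clear for (F1). If $l$ involves only the even packet, then (F2) and (F3) follow from
\[
16\,|l_1\xi_1+l_2\xi_3/2|^2=(3l_1+2l_2)^2+7l_1^2 .
\]
For any other $l$, the inequality in (F2) fails on a set of choices of measure $O(c|l|^{-6})$, and these measures are summable. The equation in (F3) is analytic in the three directions, and it holds identically only if $\sum l_n\vartheta_n=\pm\theta_j$.

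\begin{defn}
A \emph{profile} is a Gevrey function $G(s,\vartheta)$, $4$-periodic in $s$, with the following property. For each $\nu$ there is a compact subset of $(\nu-1,\nu+1)$ such that $G$ does not depend on the angles of packet $\nu$ when $s$ lies outside this set, modulo $4$.
\end{defn}

Locally in $s$, a profile depends on at most two adjacent packets. Near an integer it depends on only one. Profiles form an algebra that is closed under differentiation. By (F2), $\Delta_y$ is invertible on the profiles with mean zero.

We next choose Gevrey amplitudes $a_j(s)\ge0$. Fix a small $\varsigma>0$. At $s=0$ the amplitudes of packet $0$ are $\varsigma^3,\varsigma^4,\varsigma^5$, and all others vanish. On six successive disjoint closed subintervals of $(0,1)$ we change one amplitude at a time, monotonically:
\begin{itemize}
\item we raise the amplitudes of packet $1$ from $0$ to $1$, $\varsigma$ and $\varsigma^2$, in this order;
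\item we lower the amplitudes of packet $0$ to $0$, the smallest first and the largest last.
\end{itemize}
On $[1,2]$ we reverse these moves, with packet $2$ in place of packet $0$. We extend the amplitudes by the symmetry $(s,\nu)\mapsto(s+2,\nu+2)$. Finally we multiply them by a common positive function of $s$ so that $\sum a_j^2=4$. The following properties hold at every $s$.
\begin{enumerate}
\item[(A1)] Some packet has three positive amplitudes.
\item[(A2)] Let $I(s)=\{j:s\in\supp a_j\}$. The numbers $a_j(s)$, $j\in I(s)$, are distinct, except possibly for one coincidence between an even and an odd packet. In that case all three amplitudes of the even packet are positive.
\item[(A3)] The third largest amplitude is at most $\varsigma$ times the largest.
\end{enumerate}

Define the profiles
\begin{gather*}
\Psi=\sum_ja_j(s)\cos\theta_j,\qquad W=\np_y\Psi,\qquad B=|W|^2,\qquad P=2-\tfrac12B-\tfrac12\Psi^2,\\
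M(s)=\av{W\otimes W}=\tfrac12\sum_ja_j^2\,\xi_j^\perp\otimes\xi_j^\perp .
\end{gather*}
Since $\Delta_y\Psi=-\Psi$, the pair $(W,P)$ is a steady Euler flow on each leaf, and $\av P=0$. We have $\tr M=2$ and $M(s)+M(s+2)=2\,\Id$. Hence $M-\Id$ has mean zero in $s$.

\begin{lem}[Nondegeneracy]\label{l:nondeg}
Let $S$ be the symmetric part of $\nabla_yW$, and let $X=W\cdot\nabla_y$. If $\varsigma$ is small enough, then for every $s$:
\begin{enumerate}
\item[(a)] $S\ne0$ wherever $W=0$;
\item[(b)] the zeros of $W$ on each leaf are isolated;
\item[(c)] at each point where $W\ne0$, we have $X^nB\ne0$ for some $n\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
The matrix $S$ vanishes exactly when the trace-free part of $\nabla_y^2\Psi$ does. Consider first $\cos\theta_i+b\cos\theta_j$ with $0\le b\le1$. At a critical point $\cos\theta_i=\pm1$. By (F1), the trace-free parts of $\xi_i\otimes\xi_i$ and $\xi_j\otimes\xi_j$ are linearly independent. So $|W|+|S|$ has a positive lower bound on this compact family. By (A3), $\Psi/\max a_j$ is within $O(\varsigma)$ of the family in $C^2$. This proves (a).

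By (a), near a zero of $W$ one component of $W$ vanishes exactly on an analytic arc. If the zero were not isolated, the other component would vanish on this arc too. Then $\Psi$ and $B$ would both be constant on it, contrary to Lemma~\ref{l:arc}. If (c) failed, analyticity would make $B$ constant along a streamline, again contrary to Lemma~\ref{l:arc}.
\end{proof}

\subsection{Steady flows with perturbed frequencies}\label{s:steady}

Let $\zeta=(\zeta_1,\dots,\zeta_{10},\zeta_*)$, where $\zeta_n\in\R^2$ and $\zeta_*$ is a symmetric matrix. Put
\[
\nabla_\zeta=\sum_n(g_n+\zeta_n)\partial_{\vartheta_n},\qquad \mathsf M=M(s)+\zeta_* .
\]
Fix an integer $N\ge1$. We consider polynomials in $\zeta$ whose coefficients are profiles, and write $\equiv$ for equality modulo terms of degree at least $N$.

\begin{prop}\label{p:steady}
There are such polynomials $\Theta,\Gamma$ (vector valued) and $\chi,h,\mathsf P$ (scalar) for which $\mathsf W=\np_\zeta\div_\zeta\Theta$ satisfies
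\begin{equation}\label{e:cell}
\begin{gathered}
\mathsf M-\mathsf W\otimes\mathsf W+\np_\zeta\np_\zeta\chi\equiv\mathsf P\,\Id,\qquad
\tfrac12\tr\mathsf M+\div_\zeta\Gamma\equiv\tfrac12|\mathsf W|^2,\\
\np_\zeta h\equiv\big(\tfrac12|\mathsf W|^2+\mathsf P\big)\mathsf W .
\end{gathered}
\end{equation}
At $\zeta=0$ we have $\mathsf W=W$ and $\mathsf P=P$.
\end{prop}

\begin{proof}
\textbf{Step 1: the resonant terms.}
Let $\mathcal P$ be the set of finite sums
\[
\sum_{l\in\Z^{12}}c_l(s)\prod_ja_j(s)^{|l_j|}\cos(l\cdot\theta)
\]
with periodic Gevrey coefficients $c_l$. It is an algebra of profiles, stable under $\partial_{\vartheta_n}\partial_{\vartheta_{n'}}$. A nonzero term involves at most two adjacent packets. By (F3), such a term is annihilated by $\Delta_y+1$ exactly when $l\cdot\theta=\pm\theta_j$ for some $j$. In that case $l_j\neq0$, because every coefficient in \eqref{e:res} has absolute value at least $2$. So every element of $\mathcal P$ can be written as
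\begin{equation}\label{e:split}
\sum_jc_j(s)\,a_j\cos\theta_j+(\Delta_y+1)u,\qquad u\in\mathcal P,
\end{equation}
with Gevrey coefficients $c_j$.

We claim that, for any given $c_j$, the first sum in \eqref{e:split} is the resonant part of some $\sum_{n=2}^{12}f_n(s)\Psi^{n-1}$ with Gevrey coefficients $f_n$. By a partition of unity it suffices to prove this near a point $s_0$, where only the waves in $I(s_0)$ matter.

Regard the moments $\mathsf m_n=\av{\Psi^n}$ as polynomials in the six amplitudes of two adjacent packets. The coefficient of $a_j\cos\theta_j$ in $\Psi^{n-1}$ is the polynomial $\frac2na_j^{-1}\partial_{a_j}\mathsf m_n$. So we must show that the matrix of these coefficients, with $2\le n\le12$ and $j\in I(s_0)$, has rank $|I(s_0)|$ at $a(s_0)$. Suppose that
\[
Y=\sum_{j\in I(s_0)}d_j\,a_j^{-1}\partial_{a_j}
\]
annihilates $\mathsf m_2,\dots,\mathsf m_{12}$ at $a(s_0)$. Cumulants are polynomials in the moments, so $Y$ also annihilates the cumulants of $\Psi$ of order at most $12$.

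The relation \eqref{e:res} has length $7$. Hence the odd moments of order less than $7$ vanish, and the even moments of order less than $14$ are the same as for independent phases. It follows that, for $1\le n\le6$, the cumulant of order $2n$ is $\mathsf c_{2n}\sum_ja_j^{2n}$, where $\mathsf c_{2n}$ is the corresponding cumulant of $\cos\theta$. These constants are nonzero: we have $\av{e^{z\cos\theta}}=\prod_i(1+z^2/z_i^2)$, where the $z_i$ are the positive zeros of the Bessel function $J_0$. Therefore
\[
\sum_{j\in I(s_0)}d_j\,a_j(s_0)^{2n-2}=0,\qquad n=1,\dots,6 .
\]
If the amplitudes are distinct, the Vandermonde determinant gives $d=0$. Otherwise, by (A2), the only possible nonzero entries are $d_i=-d_j$, with $i$ in the even packet and $j$ in the odd packet. Now $\mathsf m_7$ is a positive multiple of $a_1^2a_2^2a_3^3$, where $a_1,a_2,a_3$ are the amplitudes of the even packet. They are all positive by (A2). So $Y\mathsf m_7=0$ forces $d_i=0$. This proves the claim.

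\medskip
\textbf{Step 2: the stream function.}
We construct
\[
\tilde\Psi=\Psi+\sum_{0<|\alpha|<N}\zeta^\alpha\Psi_\alpha,\qquad F(s,z)=-z+\sum_{0<|\alpha|<N}\zeta^\alpha F_\alpha(s,z),
\]
with $\Psi_\alpha\in\mathcal P$ and with $F_\alpha$ polynomial in $z$, such that
\begin{equation}\label{e:semilinear}
\Delta_\zeta\tilde\Psi\equiv F(s,\tilde\Psi),\qquad \av{\np_\zeta\tilde\Psi\otimes\np_\zeta\tilde\Psi}\equiv\mathsf M .
\end{equation}
We use induction on $|\alpha|$. The coefficient of $\zeta^\alpha$ in the first equation reads
\[
(\Delta_y+1)\Psi_\alpha=F_\alpha(s,\Psi)+u_\alpha,
\]
where $u_\alpha\in\mathcal P$ is already known. By Step 1 we can choose $F_\alpha$ to cancel the resonant part of $u_\alpha$, and then solve for $\Psi_\alpha$.

We are still free to add $\sum d_j(s)a_j\cos\theta_j$ to $\Psi_\alpha$. This adds $\sum d_ja_j^2\,\xi_j^\perp\otimes\xi_j^\perp$ to the coefficient of $\zeta^\alpha$ in the second equation. By (A1) and (F1), these matrices span all symmetric matrices at each $s$. A partition of unity in $s$ gives Gevrey functions $d_j$ for which the second equation holds.

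\medskip
\textbf{Step 3: the potentials.}
Only finitely many Fourier modes occur, and on each nonzero mode $\Delta_\zeta$ is invertible modulo degree $N$. Put $\Theta=\nabla_\zeta\Delta_\zeta^{-1}(\tilde\Psi-\av{\tilde\Psi})$, so that $\mathsf W\equiv\np_\zeta\tilde\Psi$. Let $H$ be the primitive of $F$ in $z$ for which $\mathsf P=H(\tilde\Psi)-\frac12|\mathsf W|^2$ has mean zero. The field $\Sigma=\mathsf W\otimes\mathsf W+\mathsf P\,\Id$ satisfies
\[
\div_\zeta\Sigma\equiv\big(F(\tilde\Psi)-\Delta_\zeta\tilde\Psi\big)\nabla_\zeta\tilde\Psi\equiv0,\qquad \av\Sigma\equiv\mathsf M .
\]
Let $\chi=\Delta_\zeta^{-1}\tr(\Sigma-\av\Sigma)$. Modulo degree $N$, the symmetric matrix $\Sigma-\mathsf M-\np_\zeta\np_\zeta\chi$ has zero mean, trace and divergence. A trace-free symmetric $2\times2$ matrix is determined by its value on one nonzero vector, so each Fourier coefficient is $\equiv0$. This is the first identity in \eqref{e:cell}. For the other two, take $\Gamma=\frac12\nabla_\zeta\Delta_\zeta^{-1}(|\mathsf W|^2-\av{|\mathsf W|^2})$, and take $h$ to be a primitive of $H$ evaluated at $\tilde\Psi$.
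\end{proof}

\subsection{The equation for the current}\label{s:current}

In this subsection all derivatives are taken along the leaves, and we omit the subscript $y$. For scalar profiles $\psi,\beta,\chi,h$, define
\begin{equation}\label{e:J}
\mathcal J(\psi,\beta,\chi,h)=\big(\tfrac12B-P\big)\np\psi+(W\cdot\np\psi-\beta)W-(\np\np\chi)W+\np h .
\end{equation}
In Section~\ref{s:proof} this will be the linearization of the new current.

\begin{prop}\label{p:current}
For every vector-valued profile $J$ there are profiles $\psi,\beta,\chi,h$ with $\av\psi=\av\beta=0$ and $\mathcal J(\psi,\beta,\chi,h)=J$.
\end{prop}

\begin{proof}
It suffices to find profiles with
\begin{equation}\label{e:J0}
J=\beta_0W+\psi_0\np B+(\np\np\chi_0)W+\np h_0 .
\end{equation}
Indeed, the function $c=\frac12B-P=B+\frac12\Psi^2-2$ satisfies
\[
c\,\np\psi=\np(c\psi)-\psi\np B-\psi\Psi W .
\]
So we can take $\psi=-\psi_0$, $\chi=-\chi_0$, $\beta=W\cdot\np\psi-\psi\Psi-\beta_0$ and $h=h_0-c\psi$. We then replace $(\psi,\beta,h)$ by $(\psi-\av\psi,\ \beta-\av\beta,\ h-\av\beta\Psi)$, which does not change $\mathcal J$.

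Equation \eqref{e:J0} is linear and contains $s$ as a parameter. By a partition of unity we may assume that $J$ is supported in a short interval of $s$ of one of two kinds. Either the interval is compactly contained in some $(\nu,\nu+1)$, or it surrounds an integer $\nu$ and on it $J$ and $W$ depend only on packet $\nu$. We work on the torus of the angles of the two packets, or of the one packet, concerned. A Gevrey solution on this torus, supported in the interval, is a profile.

\medskip
\textbf{Step 1: away from the zeros of $W$.}
Any three vectors in the plane are linearly dependent. Applied to $\nabla u$, $\nabla\Psi$ and $\nabla G$, this gives
\[
u\,\np\{\Psi,G\}=\np\big(u\{\Psi,G\}\big)+\{u,\Psi\}\np G+\{G,u\}W .
\]
Note that $\{\Psi,G\}=XG$. By induction on $n$, every field $u\,\np X^nB$ has the form \eqref{e:J0}, with $\chi_0=0$ and with the other unknowns supported in $\supp u$.

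At a point where $W\ne0$, Lemma~\ref{l:nondeg}(c) gives $n\ge0$ with $\{\Psi,X^nB\}\ne0$. Near this point the vectors $W$ and $\np X^nB$ form a basis. Hence every Gevrey field supported near the point has the form \eqref{e:J0}. By a partition of unity, so does every Gevrey field whose support does not meet $\{W=0\}$.

\medskip
\textbf{Step 2: near a zero of $W$.}
Choose affine coordinates $(y,z)$ centered at the zero, where $y\in\R^2$ runs along the leaves and $z$ consists of $s$ and the transverse angles. We have
\[
\div\big((\np\np\chi_0)W\big)=-S:\nabla^2\chi_0 .
\]
The matrix $S$ is trace free, and it is nonzero at the origin by Lemma~\ref{l:nondeg}(a). So this operator is strictly hyperbolic in $y$ near the origin. Its coefficients are analytic in $y$, in the transverse angles and in the amplitudes. It therefore has characteristic coordinates $(u_1,u_2)$ and a Riemann function that are analytic in all these variables. Riemann's formula \cite[Chapters 4--5]{Ga} solves
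\begin{equation}\label{e:hyp}
-S:\nabla^2\chi_0=\div J
\end{equation}
by an integral over the rectangle with corners $0$ and $(u_1,u_2)$, with an analytic kernel. This solution is defined for $|y|\le3\varrho$ and for $z$ in a neighborhood $\mathcal V$ of $0$, where $\varrho$ and $\mathcal V$ do not depend on $J$. It is Gevrey if $J$ is, and it vanishes for every $z$ with $J(\cdot,z)=0$. By Lemma~\ref{l:nondeg}(b), we can shrink $\varrho$ and then $\mathcal V$ so that
\[
W\ne0\qquad\text{on }\{\varrho\le|y|\le3\varrho\}\times\mathcal V .
\]

Let $J$ be compactly supported in $\{|y|<\varrho\}\times\mathcal V$, and let $\chi_0$ solve \eqref{e:hyp}. On each disc $|y|\le3\varrho$ the field $J-(\np\np\chi_0)W$ is divergence free. It therefore equals $\np h_0$, where $h_0$ is Gevrey and $h_0(0,z)=0$. Let $u(y)$ be a Gevrey cutoff equal to $1$ for $|y|\le\varrho$ and to $0$ for $|y|\ge2\varrho$. Then
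\[
J-\big(\np\np(u\chi_0)\big)W-\np(uh_0)
\]
is compactly supported in $\{\varrho\le|y|\le2\varrho\}\times\mathcal V$, and Step 1 applies to it.

Finitely many of the sets $\{|y|<\varrho\}\times\mathcal V$ cover the zeros of $W$ in the support of a general $J$. A last partition of unity completes the proof.
\end{proof}

\subsection{An exact formula for the new errors}\label{s:identity}

The next lemma expresses the perturbation and all new errors through four potentials. No inverse of the divergence is needed.

\begin{lem}\label{l:exact}
Let $(v,p,R,\kappa,\varphi)$ solve \eqref{e:sub}. Given smooth vector fields $\Theta,\Gamma$ and smooth functions $\chi,h$ on the torus, put
\[
\psi=\div\Theta,\qquad w=\np\psi,\qquad \Xi=\cL\Theta,\qquad A_{ij}=\partial_j^\perp v_i,
\]
and
\begin{equation}\label{e:new}
\begin{aligned}
\Pi&=\np\np\chi+2\psi A-\np\Xi-(\np\Xi)^{\mathsf t},\\
\mathsf T&=R-w\otimes w+\Pi,\\
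\kappa'&=\kappa-\tfrac12|w|^2+\div\Gamma+\omega\psi,\\
\varphi'&=\varphi-\big(\kappa'+\tfrac12|w|^2\big)w-\mathsf Tw+\np h-\cL\Gamma-A(2\Xi-\np\chi)-\psi(\div R)^\perp .
\end{aligned}
\end{equation}
Then $(v+w,p,\mathsf T,\kappa',\varphi')$ solves \eqref{e:sub} with the same source, and
\[
\int\big(\tfrac12|v+w|^2+\kappa'\big)\dd x=\int\big(\tfrac12|v|^2+\kappa\big)\dd x .
\]
\end{lem}

\begin{proof}
Since $\div v=0$, the matrix $A$ is symmetric, and so is $\mathsf T$. Direct computation gives
\[
D_tw=\np D_t\psi+w\cdot\nabla v,\qquad w\cdot\nabla v=-\div(\psi A),\qquad \div\big(\np\Xi+(\np\Xi)^{\mathsf t}\big)=\np\div\Xi .
\]
By \eqref{e:Lie}, $\div\Xi=D_t\psi$. Hence $D_tw+w\cdot\nabla v+\div\Pi=0$, which is the new momentum equation. We write it as
\[
D_tw+w\cdot\nabla v+w\cdot\nabla w+\div(\mathsf T-R)=0
\]
and take the scalar product with $w$ to express $\mathsf T:\nabla w$. The result is
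\begin{multline}\label{e:defect}
(D_t+w\cdot\nabla)\kappa'+\mathsf T:\nabla(v+w)=D_t\kappa+R:\nabla v+\div\Big(\big(\kappa'+\tfrac12|w|^2\big)w+\mathsf Tw\Big)\\
+D_t(\div\Gamma+\omega\psi)+\Pi:\nabla v-w\cdot\div R .
\end{multline}
Using $\div v=0$ again, we find
\begin{gather*}
A:\nabla v=0,\qquad \np\np\chi:\nabla v=-\div(A\np\chi),\\
\big(\np\Xi+(\np\Xi)^{\mathsf t}\big):\nabla v=\omega\div\Xi-2\div(A\Xi).
\end{gather*}
The vorticity equation $D_t\omega=-\curl\div R$ gives
\[
\omega D_t\psi+w\cdot\div R=D_t(\omega\psi)-\div\big(\psi(\div R)^\perp\big).
\]
So the second line of \eqref{e:defect} equals $\div\big(\cL\Gamma+A(2\Xi-\np\chi)+\psi(\div R)^\perp\big)$. This proves the energy equation. The integral identity follows from $\int v\cdot w=-\int\omega\psi$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:step}}\label{s:proof}

Let $\lambda=(\epsilon^{k+1}\tau U)^{-1}$ and $N=3L$. We measure length in units of $\lambda^{-1}$, time in units of $(\lambda U)^{-1}$ and velocity in units of $U$. We keep the same notation for the rescaled fields. They solve \eqref{e:sub} on $\R^2/\lambda\Z^2$, with a rescaled source. Put
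\[
\mathsf Z=\epsilon^{-k}(D_t,\partial_1,\partial_2),\qquad s=\epsilon^kt .
\]
In the norm given by the family $\epsilon^{-1}\mathsf Z$, the hypotheses \eqref{e:in} imply
\begin{equation}\label{e:scaled}
\|v\|\le\epsilon^{-2L},\qquad \|\nabla v\|\le\epsilon^{k+1},\qquad \|R\|+\|\kappa\|\le\epsilon,\qquad \|\varphi\|\le\epsilon^k .
\end{equation}
The norm $\|\cdot\|'$ is now given by the family $\epsilon(\partial_t+v'\cdot\nabla,\partial_1,\partial_2)$.

In this proof, all constants $C$ and $\rho>0$, the numbers of terms in all sums, and all profiles depend only on $L$.

We write $c\in\cS(\alpha)$ if $\|c\|_{\rho\mathsf Z}\le C\alpha$. By Lemma~\ref{l:gevrey}(a), sizes multiply under products, and $D_t$ and $\nabla$ map $\cS(\alpha)$ to $\cS(\epsilon^k\alpha)$. A fixed periodic Gevrey function of $s$ lies in $\cS(1)$. From \eqref{e:scaled} and the identity $\partial_jD_t=D_t\partial_j+\partial_jv\cdot\nabla$ we obtain, for $0\le i\le N$,
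\begin{equation}\label{e:material}
D_t^i\nabla v,\ \nabla D_t^iv\in\cS\big(\epsilon^{(k+1)(i+1)}\big),\qquad D_t^iv,\ \cL^i(v_l\mathbf e_j)\in\cS\big(\epsilon^{(k+1)i-2L}\big),
\end{equation}
where $\mathbf e_1,\mathbf e_2$ is the standard basis.

\medskip
\noindent\textbf{Step 1: adding a spatially constant stress.}
Let $M_0=M-\Id$. For $i\ge1$, let $M_i$ be the periodic primitive of $M_{i-1}$ with mean zero. Define
\[
\kappa^\flat=\sum_{i=1}^N(-1)^i\epsilon^{-ki}M_i(s):D_t^{i-1}\nabla v,\qquad
\varphi^\flat=(-1)^{N+1}\epsilon^{-kN}\sum_{j,l}(M_N)_{lj}(s)\,\cL^N(v_l\mathbf e_j).
\]
By \eqref{e:Lie}, $D_t^i\partial_jv_l=\div\cL^i(v_l\mathbf e_j)$. Hence $\kappa^\flat$ has zero spatial mean. The sum for $D_t\kappa^\flat$ telescopes, and we get
\[
D_t\kappa^\flat+M_0:\nabla v+\div\varphi^\flat=0 .
\]
By \eqref{e:material}, $\kappa^\flat\in\cS(\epsilon)$ and $\varphi^\flat\in\cS(\epsilon^L)$. Put
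\[
\zeta_*=R+(\kappa+\kappa^\flat)\Id\in\cS(\epsilon),\qquad \mathsf M=M(s)+\zeta_* .
\]
Then $\frac12\tr\mathsf M=1+\kappa+\kappa^\flat$. Since $M(s)$ is constant in space,
\begin{equation}\label{e:prepared}
\big(v,\ p-\kappa-\kappa^\flat,\ \mathsf M,\ \tfrac12\tr\mathsf M,\ \varphi+\varphi^\flat\big)
\end{equation}
solves \eqref{e:sub} with the same source. The spatial mean of its unresolved energy exceeds that of $\kappa$ by $1$, which is $U^2$ in the original units.

\medskip
\noindent\textbf{Step 2: the phases.}
Since $\lambda\ge\epsilon^{-1}$, there are $\eta_n\in2\pi\lambda^{-1}\Z^2$ with $|\eta_n-g_n|\le C\epsilon$. Let $\pi_{\nu,i}$ be a $4$-periodic Gevrey function equal to $(\nu-s)^i/i!$ on $[\nu-1,\nu+1]$. If the angle $\vartheta_n$ belongs to packet $\nu$, put
\[
\phi_n(x,t)=\eta_n\cdot x+\sum_{i=1}^N\pi_{\nu,i}(s)\,\epsilon^{-ki}D_t^{i-1}(\eta_n\cdot v).
\]
This is a well-defined function on the torus with values in $\R/2\pi\Z$. By \eqref{e:material},
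\[
\zeta_n:=\nabla\phi_n-g_n\in\cS(\epsilon).
\]
When $|s-\nu|\le1$ modulo $4$, the sum for $D_t\phi_n$ telescopes. There $D_t\phi_n$ equals
\[
d_n:=\pi_{\nu,N}(s)\,\epsilon^{-kN}D_t^N(\eta_n\cdot v)\in\cS(\epsilon^L).
\]
For all other $s$, no profile depends on $\vartheta_n$.

We write $u\in\cO(\alpha)$ if $u$ is a finite sum
\[
u=\sum_ic_i(x,t)\,G_i\big(s,\phi(x,t)\big),\qquad c_i\in\cS(\alpha),\quad G_i\text{ a profile}.
\]
Below, profiles are always evaluated at $(s,\phi)$. Sizes multiply under products. For $c\in\cS(\alpha)$ and a profile $G$, the chain rule gives
\begin{equation}\label{e:rules}
\begin{aligned}
\nabla(cG)&=c\,\nabla_\zeta G+(\nabla c)G=c\,\nabla_\zeta G+\cO(\epsilon^k\alpha)=c\,\nabla_yG+\cO(\epsilon\alpha),\\
D_t(cG)&=(D_tc)G+\epsilon^kc\,\partial_sG+c\sum_nd_n\partial_{\vartheta_n}G\in\cO(\epsilon^k\alpha).
\end{aligned}
\end{equation}
In particular, $\cL$ maps $\cO(\alpha)$ to $\cO(\epsilon^k\alpha)$.

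\medskip
\noindent\textbf{Step 3: the principal perturbation.}
Substitute the functions $\zeta_n$ and $\zeta_*$ into the polynomials of Proposition~\ref{p:steady}. This gives potentials $\Theta,\Gamma,\chi,h\in\cO(1)$, and each relation $\equiv$ becomes an equality up to $\cO(\epsilon^N)$. Apply Lemma~\ref{l:exact} to the solution \eqref{e:prepared} with these potentials.

In \eqref{e:new}, every term that contains $A$, $\omega$, $\Xi$, $\cL\Gamma$ or $\div\mathsf M$ lies in $\cO(\epsilon^k)$. So does the old current $\varphi+\varphi^\flat$. By \eqref{e:rules}, in the other terms we may replace $\nabla$ by $\nabla_\zeta$ at the cost of $\cO(\epsilon^k)$. The three identities \eqref{e:cell} then give
\begin{equation}\label{e:claim}
w=\mathsf W+\cO(\epsilon^k),\qquad \mathsf T=\mathsf P\,\Id+\cO(\epsilon^k),\qquad \kappa'\in\cO(\epsilon^k),\qquad \varphi'\in\cO(\epsilon^{k+n})
\end{equation}
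with $n=0$.

\medskip
\noindent\textbf{Step 4: removing the current.}
Suppose that potentials in $\cO(1)$ give \eqref{e:claim} for some $n<L$. Put $\alpha=\epsilon^{k+n}$, and write $\varphi'=\sum c_iJ_i$ with $c_i\in\cS(\alpha)$ and profiles $J_i$. By Proposition~\ref{p:current}, there are profiles with
\[
\mathcal J(\psi_i,\beta_i,\chi_i,h_i)=-J_i,\qquad \av{\psi_i}=\av{\beta_i}=0 .
\]
Add to $\Theta,\Gamma,\chi,h$, respectively, the functions
\[
\sum c_i\nabla_y\Delta_y^{-1}\psi_i,\qquad \sum c_i\nabla_y\Delta_y^{-1}\beta_i,\qquad \sum c_i\chi_i,\qquad \sum c_ih_i .
\]
Denote the resulting changes by a dot. In \eqref{e:new}, the terms that contain $A$, $\omega$, $\Xi$, $\cL\Gamma$ or $\div\mathsf M$ change by $\cO(\epsilon^k\alpha)$. Terms quadratic in the changes lie in $\cO(\alpha^2)$. Both classes are contained in $\cO(\epsilon\alpha)$. By \eqref{e:claim}, up to $\cO(\epsilon)$ we have
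\[
w=W,\qquad \mathsf T=P\,\Id,\qquad \kappa'+\tfrac12|w|^2=\tfrac12B .
\]
Therefore, by \eqref{e:rules} and up to $\cO(\epsilon\alpha)$,
\begin{align*}
\dot w&=\sum c_i\np_y\psi_i,\qquad \big(\kappa'+\tfrac12|w|^2\big)^{\textstyle\cdot}=\sum c_i\beta_i,\\
\dot{\mathsf T}&=-W\otimes\dot w-\dot w\otimes W+\sum c_i\np_y\np_y\chi_i,\\
\dot\varphi'&=-\big(\tfrac12B+P\big)\dot w-\sum c_i\beta_iW-\dot{\mathsf T}W+\sum c_i\np_yh_i\\
&=\sum c_i\,\mathcal J(\psi_i,\beta_i,\chi_i,h_i)=-\varphi' .
\end{align*}
The changes of $w$, $\mathsf T$ and $\kappa'$ lie in $\cO(\alpha)\subset\cO(\epsilon^k)$. So the new potentials give \eqref{e:claim} with $n+1$ in place of $n$. After $L$ repetitions, $\varphi'\in\cO(\epsilon^{L+1})$.

Set $v'=v+w$. Let $R'$ be the trace-free part of $\mathsf T$, and move the trace into the pressure. We obtain a solution of \eqref{e:sub} with
\begin{equation}\label{e:final}
w,\ \nabla v'\in\cO(1),\qquad R',\ \kappa'\in\cO(\epsilon^k),\qquad \varphi'\in\cO(\epsilon^{L+1}).
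\end{equation}
Step 1 and Lemma~\ref{l:exact} give \eqref{e:gain}.

\medskip
\noindent\textbf{Step 5: the new norms.}
Regard a representation $\sum c_iG_i$ of $u\in\cO(\alpha)$ as a function of the independent variables $(x,t,s,\vartheta)$. Its norm for the family $\rho(\mathsf Z,\partial_s,\partial_\vartheta)$ is at most $C\alpha$. By \eqref{e:rules}, the operators $\partial_j$ and $D_t$ act on such representations as the vector fields
\[
\partial_j+\sum_n(g_n+\zeta_n)_j\partial_{\vartheta_n},\qquad D_t+\epsilon^k\partial_s+\sum_nd_n\partial_{\vartheta_n}.
\]
These fields, and the one that represents $D_t+w\cdot\nabla$, are combinations of $\mathsf Z,\partial_s,\partial_\vartheta$ whose coefficients have norm at most $C$. By Lemma~\ref{l:gevrey}(b), any product of $n$ of them maps $u$ to a function bounded by $C^{n+1}(n!)^2\alpha$. Hence $\|u\|'\le C\alpha$ once $\epsilon$ is small in terms of $L$.

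We apply this to \eqref{e:final} and to $v\in\cO(\|v\|)$, and return to the original units. This gives
\begin{gather*}
\|v'\|'\le C(\|v\|+U),\qquad \|\nabla v'\|'\le C\lambda U=C\epsilon/\tau',\qquad \|w\|'\le CU,\\
\|R'\|'+\|\kappa'\|'\le C\epsilon^kU^2,\qquad \|\varphi'\|'\le C\epsilon^{L+1}U^3 .
\end{gather*}
Choosing $\bar\epsilon(L)\le1/(2C)$ proves \eqref{e:out}. Every phase $\phi_n$ and every coefficient $c_i$ was obtained from the old solution by differentiation and multiplication, according to fixed rules. The nonlocal operations were applied only to profiles. This proves the assertion on locality, and completes the proof of Proposition~\ref{p:step}. \qed

\section{Density of strongly wild initial data}\label{s:wild}

\begin{proof}[Proof of Theorem~\ref{main1}]
It suffices to approximate a divergence-free trigonometric polynomial $v^{\rm in}$. The classical solution $(\bar v,\bar p)$ with this datum exists on $[0,T]$. It is analytic in $x$, with a radius that is bounded below on $[0,T]$ \cite{BB,LO}. By the abstract Cauchy--Kovalevskaya theorem it is analytic in $(x,t)$.

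Take $\sigma=1$, $Q=0$ and $C_0=1+7/m_0$. Since $\gamma<\frac13$, we can choose $m_0$ so large that
\[
c:=\frac{1-\gamma}2-\frac2{m_0^3}-\gamma\,C_0\Big(1+\frac1{m_0^2}\Big)>0 .
\]
Let $u$ be a smooth strictly increasing function on $[0,T]$ with $\|u\|_{C^1}\le1$, and let $u_0$ be its mollification at scale $r_0$. Put
\[
e=\|v^{\rm in}\|_{L^2}^2+2E_0-\delta_0u,\qquad (v_0,p_0,R_0,\kappa_0,\varphi_0)=\big(\bar v,\bar p,0,-\tfrac12\delta_0u_0,0\big).
\]
This solves \eqref{e:sub} with source $\frac12e_0'$, and the identity in \eqref{e:level} holds. For small $\delta_0$, Lemma~\ref{l:gevrey}(b) bounds $\|\bar v\|_{(0)}+\|\nabla\bar v\|_{(0)}$ independently of $\delta_0$. Also $\|\kappa_0\|_{(0)}\le\delta_0$. So we have a state of level $0$, and the required smallness of $\delta_0$ does not depend on $u$.

Proposition~\ref{p:iter} gives a solution $v$ that lies in every H\"older space with exponent below $\frac13$. Its energy $e$ is strictly decreasing, and $\mathcal D[v]=\frac12e'\le0$. By \eqref{e:par} and \eqref{e:incr},
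\[
\|v-\bar v\|_{C^\gamma(\T^2\times[0,T])}\le C\sum_q\delta_q^c\le C\delta_0^c .
\]
Thus $v(\cdot,0)\to v^{\rm in}$ in $C^\gamma$ as $\delta_0\to0$.

Now fix $\delta_0$ with $r_0<T/4$, and take infinitely many functions $u$ that agree on $[0,T/2]$. The resulting solutions have different energy profiles. By Proposition~\ref{p:iter} they all agree on $[0,T/4]$, so their common initial value is strongly wild. The second assertion of the theorem follows because mollifications of a $C^\gamma$ field converge to it in $C^{\gamma'}$.
\end{proof}

\begin{appendices}

\section{Streamlines of sums of plane waves}

We use the following theorem of Ax \cite{Ax}. \emph{If $u_1,\dots,u_r\in\C[[t]]$ are linearly independent over $\mathbb Q$ modulo constants, then $\C(u_1,\dots,u_r,e^{u_1},\dots,e^{u_r})$ has transcendence degree at least $r+1$ over $\C$.}

\begin{lem}\label{l:arc}
Let $\Psi(y)=\sum_{j=1}^na_j\cos(\xi_j\cdot y+c_j)$ on $\R^2$, where $n\ge2$, all $a_j\neq0$, and the $\xi_j$ are pairwise nonparallel unit vectors. There is no nonconstant analytic arc on which $\Psi$ and $|\nabla\Psi|^2$ are both constant.
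\end{lem}

\begin{proof}
Suppose that $\Psi=C_1$ and $|\nabla\Psi|^2=C_2$ on an arc $y(t)$. The arc is not contained in a line. Otherwise $\Psi$ would solve $\Delta\Psi=-\Psi$ with constant Cauchy data on a segment. By uniqueness of analytic solutions it would depend only on the normal variable, which is false.

Let $g_1,\dots,g_r$ be a $\Z$-basis of the group generated by the $\xi_j$. Then $r\ge2$. The functions $P_1=\Psi-C_1$ and $P_2=|\nabla\Psi|^2-C_2$ are Laurent polynomials in the variables $z_l=e^{ig_l\cdot y}$.

Since the arc is not straight, the series $ig_l\cdot y(t)$ are linearly independent over $\mathbb Q$ modulo constants. They generate a field of transcendence degree at most $2$. By Ax's theorem, the functions $z_l(y(t))$ generate a field of transcendence degree at least $r-1$. The Laurent polynomials that vanish on the arc therefore form a prime ideal of height one. This ideal is principal. So $P_1$ and $P_2$ have a common factor $P_0$ that is not a monomial.

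The Newton polytope of $P_1$ is the convex hull in $\R^r$ of the exponents corresponding to the vectors $\pm\xi_j$. It contains $0$ in its interior, and the polytope of $P_0$ is a Minkowski summand of it. There is a linear functional that selects an edge of the first polytope and a segment in the second. Indeed, the graph of edges is connected. If every edge corresponded to a point of the summand, then all vertices would correspond to the same point, and the summand would be a point.

No three points of the unit circle are collinear. So this edge contains exactly two exponents of $P_1$, which correspond to distinct unit vectors $\xi$ and $\xi'$. Let $\mathsf x$ and $\mathsf x'$ be the corresponding terms of $P_1$. The initial forms of $P_1$ and $P_2$ for our functional are
\[
\mathsf x+\mathsf x'\qquad\text{and}\qquad-\big(\mathsf x^2+2(\xi\cdot\xi')\,\mathsf x\mathsf x'+\mathsf x'^2\big).
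\]
The initial form of $P_0$ divides both. It is not a monomial, so it has a zero in $(\C^*)^r$. At that zero $\mathsf x'=-\mathsf x$ and $(1-\xi\cdot\xi')\mathsf x^2=0$, which is impossible.
\end{proof}

\section{Analytic tools for the convex integration scheme}

The vector fields in the following lemma need not commute.

\begin{lem}\label{l:gevrey}
Let $Z=(Z_1,\dots,Z_d)$ be a family of smooth vector fields.
\begin{enumerate}
\item[(a)] We have $\|uu'\|_Z\le\|u\|_Z\|u'\|_Z$ and $\|Z_iu\|_{Z/2}\le3\|u\|_Z$.
\item[(b)] Let $Z_i'=\sum_jc_{ij}Z_j$, where $\|c_{ij}\|_{\rho Z}\le A$. Then
\[
|u|_{Z',n}\le(2dA/\rho)^n(n!)^2\,\|u\|_{\rho Z}\qquad\text{for all }n\ge0 .
\]
\item[(c)] Let $\Phi=(\Phi_1,\dots,\Phi_{d'})$ satisfy $\|Z_i\Phi_l\|_Z\le1$. Then $\|G\circ\Phi\|_{\rho Z}\le2\|G\|_\partial$ for $\rho=\frac1{4(d+d')}$.
\end{enumerate}
\end{lem}

\begin{proof}
The first estimate in (a) follows from the Leibniz rule and $\binom nj(j!\,(n-j)!)^2\le(n!)^2$. The second follows from $2^{-n}(n+1)^2\le3$.

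For (b), expand $Z'_{i_1}\cdots Z'_{i_n}u$. For each of the $d^n$ choices of the indices $j$, the Leibniz rule gives a sum of products
\[
(Z^{I_1}c)\cdots(Z^{I_n}c)(Z^{I_0}u),\qquad |I_0|+\dots+|I_n|=n,
\]
where $Z^I$ is a product of $|I|$ fields. Each product is at most
\[
(A/\rho)^n\|u\|_{\rho Z}\prod_l(|I_l|!)^2\le(A/\rho)^n\|u\|_{\rho Z}\,n!\prod_l|I_l|!\,.
\]
The sum of $\prod_l|I_l|!$ over all these products is the value at $z=0$ of $\big((1-z)^{-1}\partial_z\big)^n(1-z)^{-1}$. This equals $(2n-1)!!\le2^nn!$, which proves (b).

For (c), apply (b) on the product space to the family $(Z,\partial)$ and the fields $Z_i+\sum_l(Z_i\Phi_l)\partial_l$. Then restrict to the graph of $\Phi$.
\end{proof}

\end{appendices}

\end{document}
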